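\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{natbib}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\word}{word}
\DeclareMathOperator{\Dec}{Dec}

\title{Polynomial Inapproximability of Max 3-CSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Max $k$-CSP, we are given constraints on $k$ variables each and seek an assignment satisfying as many of them as possible.
We study this problem when the alphabet is part of the input.
For every constant $A$, we show that there is an $\eps>0$ such that a polynomial-time $N^{\eps}$-approximation for Max 3-CSP on instances of size $N$ would decide 3SAT with $n$ clauses in $2^{O(n/\log^A n)}$ time.
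The recent algorithms refuting the Exponential Time Hypothesis achieve $A=1/2$.
Earlier reductions from 3SAT gave only subpolynomial factors for every constant arity.
The main step is an unconditional construction of a verifier for 3SAT with four adaptive queries and perfect completeness.
Its proof length and alphabet size are $2^{O(t)}$ and its soundness error is $2^{-\Omega(t)}$, where $t=O(n/\log^A n)$.
Three of the four honest answers are obtained by permuting coordinates, and we use this property to replace them with two non-adaptive queries.
\end{abstract}

\section{Introduction}

Constraint satisfaction problems (CSPs) are among the basic problems of combinatorial optimization.
They express the acceptance probability of probabilistically checkable proofs (PCPs) and the value of one-round multi-prover games, and they are the starting point of most inapproximability results.

An instance of Max $k$-CSP consists of a set of variables, a finite alphabet, and a list of constraints.
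Each constraint names $k$ variables and gives a truth table on their values.
The goal is to satisfy as many constraints as possible.
We write $N$ for the length of the instance.

We consider constant arity $k$ and unrestricted alphabets.
The Sliding Scale Conjecture of \citet{BGLR93} predicts that, for some constant $k$, this problem is hard to approximate within a fixed power of $N$.
Establishing such a factor has remained open, even with subexponential-time reductions~\citep{DM18,Mos19}.
We give such a reduction for $k=3$.

\subsection{Related Work}

\paragraph{Polynomial and quasi-polynomial reductions.}
Building on the low-degree tests of \citet{RS97} and \citet{AS03}, \citet{DFKRS11} proved NP-hardness within $2^{\log^{1-\delta}N}$ for every fixed $\delta>0$, with an arity depending on $\delta$.
\citet{DHK15} obtained polynomially small soundness error with $\operatorname{poly}(\log\log N)$ queries.
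For arity two, parallel repetition~\citep{Raz98} excludes the factor $2^{\log^{1-\delta}N}$ unless NP has quasi-polynomial-time algorithms, while \citet{CHK11} gave an $O(N^{1/3})$-approximation.
For a large constant alphabet of size $R$, \citet{MZ25} proved NP-hardness within $R^{k-1-\delta}$.

\paragraph{Subexponential reductions.}
\citet{Din16} showed under Gap-ETH that an $N^{\eps}$-approximation for Max 2-CSP requires time $N^{\Omega(\exp(1/\eps))}$.
For every fixed $\eps$, this lower bound is still polynomial.
Under the Exponential Time Hypothesis (ETH), her reduction excludes a polynomial-time $N^{1/(\log\log\log N)^c}$-approximation for some constant $c$.
\citet{MR17} proved almost-polynomial hardness for dense instances.
\citet{DM18} obtained a factor almost linear in the number of variables, but their alphabet is superpolynomial in this number.
Polynomial factors are known for related problems under average-case assumptions, for example for the densest subhypergraph problem~\citep{App13}.

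\paragraph{Hypotheses after ETH.}
ETH was recently refuted by \citet{OAI26} and \citet{Cla26}, and 3SAT with $n$ clauses can now be solved in $2^{O(n/\sqrt{\log n})}$ time.
The \citet{MIT26} advocates returning to the Satisfiability Hypothesis (SH) of \citet{SH90}, which excludes time $2^{n^{1-\delta}}$ for every $\delta>0$.
They also describe a family of hypotheses proposed by Li, which exclude randomized $2^{n/\log^c n}$-time algorithms for CNF formulas of length $n$ and remain open for all $c\ge1/2$.
Any one member of this family implies the following assumption.

\begin{hypothesis}\label{hyp}
For some constant $A$, no deterministic algorithm decides 3SAT with $n$ clauses in $2^{O(n/\log^A n)}$ time.
\end{hypothesis}

\subsection{Our Results}

For every constant $A$, we prove two results.

\begin{enumerate}
\item We construct a verifier for 3SAT with four adaptive queries, perfect completeness, and soundness error $2^{-\Omega(t)}$, whose randomness and answer length are $O(t)$ for some $t=O(n/\log^A n)$ (Theorem~\ref{thm:pcp}).
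Thus, the error is polynomially small in both the proof length and the alphabet size.

\item We reduce 3SAT to Max 3-CSP in deterministic $2^{O(n/\log^A n)}$ time with a gap of $N^{\eps}$, where $\eps>0$ depends only on $A$ (Theorem~\ref{thm:main}).
Under Hypothesis~\ref{hyp}, there is therefore an $\eps>0$ for which Max 3-CSP has no polynomial-time $N^{\eps}$-approximation.
The instances are tripartite, so the same holds for the value of three-prover games.
\end{enumerate}

To our knowledge, this is the first polynomial inapproximability factor for a CSP of constant arity based on the worst-case hardness of 3SAT.
It does not prove the Sliding Scale Conjecture: Hypothesis~\ref{hyp} is stronger than SH, and the instances of arity three have small completeness.
The case of arity two remains open.

The verifier runs $m$ low-degree tests in parallel.
The $m$ polynomials needed for these tests do not fit into one answer.
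However, each has only $o(\log n)$ bits, so their \emph{sorted} list has a short description.
The remaining information is the sorting permutation.
We never ask for this permutation, and instead test that the proof applies one fixed permutation to the verifier's messages.

Replacing an assignment by its multiplicities and a bijection appears in the lower bound for subgraph isomorphism of \citet{CFG17}.
Our tags have the form of the one-time keys of \citet{Lam79}, although their analysis is purely combinatorial.
We also use the standard aggregation of queries along curves~\citep{DFKRS11}, conditioning on earlier coordinates as in \citet{Raz98}, and the decomposition into dense sources of \citet{GLMWZ16} and \citet{CDGS18}.

\section{Preliminaries}

\subsection{Notation and Basic Concepts}

All logarithms are binary, and $\dist$ denotes Hamming distance.
The \emph{value} of a CSP instance is the largest fraction of its constraints satisfied by one assignment.
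A verifier chooses its coins uniformly from a finite set and reads entries of fixed proof tables.
It is \emph{adaptive} if a query may depend on earlier answers.

For a random variable $X$ with values in a specified finite set $\mathcal X$, its \emph{deficiency} given $W$ is
\[
 \df(X\mid W)=\log|\mathcal X|-H(X\mid W).
\]
This is the expected Kullback--Leibler (KL) divergence of the conditional law of $X$ from the uniform law.
Deficiency is nonnegative and satisfies the chain rule.
Adding $W'$ to the condition increases it by an amount between $0$ and $H(W')$.
In particular, $\sum_v\df(X_v\mid W)\le\df(X_1,\ldots,X_m\mid W)$.

If $\mathbb P_0(\mathcal E)\le2^{-k}$, then data processing for the indicator of $\mathcal E$ gives
\begin{equation}\label{eq:avoid}
 \mathbb P(\mathcal E)\le\frac{\mathrm{KL}(\mathbb P\,\|\,\mathbb P_0)+1}{k}.
\end{equation}
This bound is linear in the divergence, so we may apply it conditionally and then average.

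\subsection{Known Tools}

\begin{lemma}[\citet{Mar86}]\label{lem:marton}
Every random $X\in\{\pm1\}^t$ can be coupled with a uniform $u\in\{\pm1\}^t$ so that $\E\dist(X,u)\le\sqrt{t\df(X)}$.
\end{lemma}

\begin{lemma}[\citet{FKN02}]\label{lem:fkn}
If $f:\{\pm1\}^t\to\{\pm1\}$ has Fourier weight at least $1-\delta$ on level one, then it differs from some function $\pm u_j$ on an $O(\delta)$ fraction of inputs $u$.
\end{lemma}

\begin{lemma}[\citet{BS08,Din07}]\label{lem:gap}
There are a constant $\eps_0>0$, positive integers $c_0,\Delta$, and a polynomial-time reduction that maps a 3-CNF formula with a sufficiently large number $n$ of clauses to a 3-CNF formula $\psi$ with $n_1$ clauses, where $n\le n_1\le n\log^{c_0}n$ and every variable occurs at most $\Delta$ times.
Satisfiable inputs yield satisfiable outputs.
For unsatisfiable inputs, every assignment violates at least $\eps_0n_1$ clauses of $\psi$.
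\end{lemma}

The lower bound $n_1\ge n$ is obtained by taking disjoint copies.

\begin{lemma}[\citet{HKSS24}]\label{lem:ldt}
There is a constant $\theta\in(0,1]$ with the following property.
Let $f:\F_q^d\to\F_q$, assign a polynomial of degree at most $D$ to every line in $\F_q^d$, and let $\beta>(D/q)^\theta$.
If the polynomial of a uniform line agrees with $f$ at a uniform point of this line with probability at least $2\beta$, then some polynomial of total degree at most $D$ agrees with $f$ on at least a $\beta$ fraction of $\F_q^d$.
\end{lemma}

We also use explicit regular expanders of constant degree, which exist for every number of vertices.
A uniform walk with $\tau$ vertices on such a graph avoids any fixed vertex set of constant positive density with probability $2^{-\Omega(\tau)}$~\citep{AKS87,HLW06}.

\section{Testing a Hidden Permutation}\label{sec:perm}

We encode a graph as a string of signs and design a test that compares distances between such strings.
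We then show that this comparison forces a single vertex permutation to explain most accepted pairs of graphs.

\subsection{Words and Tags}

Fix a positive integer $L$ and an even integer $t$, and let $T=7t/2$.
All cubic graphs below are simple, and each comes with a numbering of its edges.

\begin{definition}
Let $G$ be a cubic graph on $t$ vertices, and let $r\in\{\pm1\}^t$.
The string $\word(G,r)\in\{\pm1\}^T$ has two positions for each vertex $i$, both containing $r_i$, and one position for each edge number, containing $r_ir_j$ if the edge with this number is $ij$.
\end{definition}

A \emph{tag array} is a sequence $Y=(Y_i^{+1},Y_i^{-1})_{i\in[T]}$ of pairs of $L$-bit strings.
For $x\in\{\pm1\}^T$, let $Y[x]=(Y_i^{x_i})_{i\in[T]}$.
Our test requires $Y[x]$ to be recovered from $Y'[x']$, where $Y'$ is another tag array.

\begin{lemma}\label{lem:tags}
Fix any function $\Pi$.
All but a $2^{-T}$ fraction of tag arrays $Y$ have the following property.
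For every tag array $Y'$ and all $x,x',\tilde x,\tilde x'\in\{\pm1\}^T$ with $\Pi(x,Y'[x'])=Y[x]$ and $\Pi(\tilde x,Y'[\tilde x'])=Y[\tilde x]$,
\[
 \dist(x,\tilde x)\le\dist(x',\tilde x')+5T/L.
\]
\end{lemma}
\begin{proof}
Fix four strings violating the inequality, and put $k=\dist(x,\tilde x)$ and $k'=\dist(x',\tilde x')$.
As $Y'$ varies, the pair $(Y'[x'],Y'[\tilde x'])$ takes $2^{L(T+k')}$ values.
For each value, the two equations prescribe $T+k$ distinct tags of $Y$, and therefore hold with probability at most $2^{-L(T+k)}$.
Thus, these four strings exclude at most a $2^{-5T}$ fraction of tag arrays.
There are at most $2^{4T}$ choices of the strings.
\end{proof}

\subsection{From Distances to a Permutation}

\begin{lemma}\label{lem:iso}
For every $\eps>0$, there is a $\delta>0$ with the following property.
Let $(G,r,G',r')$ be a random tuple, where $G,G'$ are cubic graphs on $[t]$ and $r,r'\in\{\pm1\}^t$.
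Write $x=\word(G,r)$ and $x'=\word(G',r')$.
Suppose that $\df(r)\le\delta t$, that $H(G,G')\le\delta t$, and that any two tuples in the support satisfy
\begin{equation}\label{eq:dist}
 \dist(x,\tilde x)\le\dist(x',\tilde x')+\delta t.
\end{equation}
Then some fixed permutation $\phi$ of $[t]$ satisfies $\E|\phi(G)\triangle G'|\le\eps t$, where $\triangle$ is the symmetric difference of edge sets.
\end{lemma}
\begin{proof}
In this proof, $o(1)$ denotes a quantity that tends to zero with $\delta$, uniformly in $t$ and in the distribution, and $o(t)=o(1)t$.

\paragraph{Making the signs uniform.}
Let $J=(G,G')$, so that $\df(r\mid J)\le2\delta t$.
By \eqref{eq:dist}, fixing $(J,r')$ confines $r$ to a Hamming ball of radius $\delta t$.
Hence, $H(r\mid J,r')=o(t)$, and it follows that $\df(r'\mid J)=o(t)$.
We apply Lemma~\ref{lem:marton} to $r$ and to $r'$ for each value of $J$.
This extends the tuple by vectors $u$ and $u'$, each of which is uniform and independent of $J$, with $\E\dist(r,u)=o(t)$ and $\E\dist(r',u')=o(t)$.

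Let $X=\word(G,u)$ and $X'=\word(G',u')$.
Changing one sign changes five positions of a word.
Therefore, \eqref{eq:dist} gives a positive number $\delta_1=o(1)$ such that \emph{every} coupling of two copies of the extended tuple satisfies
\begin{equation}\label{eq:inner}
 \E\langle X,\tilde X\rangle\ge\E\langle X',\tilde X'\rangle-\delta_1t.
\end{equation}
We use two different couplings.

\paragraph{Finding the permutation.}
Set $\rho=\sqrt{\delta_1}$.
Obtain $\tilde u'$ from $u'$ by flipping each coordinate independently with probability $(1-\rho)/2$.
Complete the two tuples independently, using their conditional laws given $u'$ and $\tilde u'$, respectively.
If $Z$ is a function of the tuple and $g=\E[Z\mid u']$, then
\[
 \E[Z\tilde Z]=\sum_{I\subseteq[t]}\rho^{|I|}\hat g(I)^2.
\]
In particular, the edge positions of $X'$ contribute nonnegatively, and $\E\langle X',\tilde X'\rangle\ge2\rho t$.

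Given $J$, the variables $u_1,\ldots,u_t$ and the entries of $X$ at edge positions are distinct nonconstant characters of the uniform vector $u$.
They therefore have mean zero and are orthonormal, also without conditioning.
Let $W_i=\sum_j\E[u_iu'_j]^2\le1$ and $W=\sum_iW_i$.
Bessel's inequality, applied to each $u'_j$, bounds the sum of $\E[X_au'_j]^2$ over all $j$ and all edge positions $a$ by $t-W$.
Since each $u_i$ occurs twice in $X$, we obtain
\[
 \E\langle X,\tilde X\rangle\le\rho\bigl(2W+(t-W)\bigr)+\rho^2T.
\]
By \eqref{eq:inner}, $W\ge t-\rho T-\delta_1t/\rho=t-o(t)$.
Thus, $W_i=1-o(1)$ for all but $o(t)$ indices $i$.

For such an index, $g_i=\E[u_i\mid u']$ takes values in $[-1,1]$ and has level-one weight $W_i$.
Its squared $L_2$-distance from its sign is at most $1-\E g_i^2\le1-W_i$.
Applying Lemma~\ref{lem:fkn} to this sign gives an index $\phi(i)$ and a sign $e_i$ with $\E[e_iu_iu'_{\phi(i)}]=1-o(1)$.
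By Bessel's inequality, these indices $\phi(i)$ are distinct.
We extend $\phi$ to a permutation and choose the remaining signs arbitrarily.
The expected number of indices with $u_i\ne e_iu'_{\phi(i)}$ is then $o(t)$.

\paragraph{Comparing the graphs.}
For $c\in\{\pm1\}^t$, let
\[
 \Phi_J(c)=\sum_{ij\in G'}c_ic_j-\sum_{ij\in\phi(G)}c_ic_j.
\]
The graph $\phi(G)\triangle G'$ has maximum degree at most six, so it has a matching containing at least $1/11$ of its edges.
Choose $c$ uniformly, subject to every matching edge contributing $+1$ to $\Phi_J(c)$.
All other terms have mean zero.
Hence, some vector $c=c(J)$ satisfies $\Phi_J(c)\ge|\phi(G)\triangle G'|/11$.

For the second coupling, set $\tilde J=J$ and $\tilde u'_j=c_ju'_j$.
Since $u'$ is uniform and independent of $J$, the pair $(\tilde J,\tilde u')$ has the correct law, and we complete it to a tuple by conditional sampling.
In expectation, $u_i\tilde u_i=c_{\phi(i)}$ for all but $o(t)$ indices.
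Consequently,
\[
 \E\langle X',\tilde X'\rangle-\E\langle X,\tilde X\rangle=\E\,\Phi_J(c)\pm o(t).
\]
Together with \eqref{eq:inner}, this gives $\E|\phi(G)\triangle G'|=o(t)$.
\end{proof}

\subsection{Encoding Messages by Graphs}

We next use graphs to carry messages through the permutation.
Proofs of statements marked with (*) appear in Section~\ref{sec:omitted}.

\begin{lemma}[*]\label{lem:code}
For every sufficiently large even $\ell$, we can construct $2^\ell$ cubic graphs $G_\mu$ on $[\ell]$ in $2^{O(\ell\log\ell)}$ time with the following properties.
In each graph, every set of $k\le\ell/2$ vertices has at least $k/10$ outgoing edges.
For $\mu\ne\mu'$, every bijection of $[\ell]$ maps more than $\ell/10$ edges of $G_\mu$ to non-edges of $G_{\mu'}$.
\end{lemma}

For a sequence $\boldsymbol\mu=(\mu_1,\ldots,\mu_m)$, let $G(\boldsymbol\mu)$ be the disjoint union of the graphs $G_{\mu_v}$ on the vertex set $[m]\times[\ell]$.
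We number each edge by its block $v$ and its number in $G_{\mu_v}$.
With $t=m\ell$, the positions of $\word(G(\boldsymbol\mu),r)$ then form $m$ blocks of equal length.
Permuting these blocks has the same effect as permuting $\boldsymbol\mu$ and the blocks of $r$.

\begin{lemma}\label{lem:blocks}
For every permutation $\phi$ of $[m]\times[\ell]$, there is a map $\pi:[m]\to[m]$ such that all sequences $\boldsymbol\mu,\boldsymbol\mu'$ satisfy
\[
 |\{v:\mu_v\ne\mu'_{\pi(v)}\}|\le\frac{1000}{\ell}\,|\phi(G(\boldsymbol\mu))\triangle G(\boldsymbol\mu')|.
\]
\end{lemma}
\begin{proof}
Partition the vertices of block $v$ according to the blocks containing their images, and let $\pi(v)$ be the image block of a largest part.
Let $k_v$ count the edges in block $v$ of $G(\boldsymbol\mu)$ whose images are not edges of $G(\boldsymbol\mu')$.
It suffices to show that $k_v\le\ell/1000$ implies $\mu_v=\mu'_{\pi(v)}$.

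Every edge between two parts is counted by $k_v$.
By expansion, the parts of size at most $\ell/2$ contain at most $20k_v\le\ell/50$ vertices in total.
The remaining vertices form the largest part.
Extend the restriction of $\phi$ to this part to a bijection from block $v$ onto block $\pi(v)$.
This bijection maps at most $k_v+3\ell/50<\ell/10$ edges to non-edges, so Lemma~\ref{lem:code} gives $\mu_v=\mu'_{\pi(v)}$.
\end{proof}

\section{The Four-Query Verifier}\label{sec:verifier}

Fix a positive integer $A$, and let $\psi$ be the formula of Lemma~\ref{lem:gap}.
We describe the objects used by the verifier, present it in Algorithm~\ref{alg:verifier}, and then analyze it.

\subsection{Blocks, Surfaces, and Records}

\paragraph{Parameters.}
Choose $q=2^b$ with $\log n\le q<2\log n$, and write $\F=\F_q$.
Set
\[
 h=\lceil q^{1/4}\rceil,\qquad d=4(A+c_0+1),\qquad D=dh,\qquad m=\lceil3n_1/h^d\rceil.
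\]
Let $L$ be a sufficiently large integer constant depending on $A$, and set
\[
 \ell=2Lb,\qquad t=m\ell,\qquad T=7t/2,\qquad \tau=\lceil mb/L\rceil,\qquad \sigma=mb/L^2.
\]
We assume that $n$ is sufficiently large in terms of $A$ and $L$.
Since $h^d\ge\log^{A+c_0+1}n$, we have $t=O(n/\log^A n)$.
Moreover, $m\ge n/\log^{O(1)}n$ and $\sigma=t/(2L^3)$.

\paragraph{Blocks and marked variables.}
Fix $S\subseteq\F$ of size $h$.
After adding unused variables, we partition the variables of $\psi$ into $m$ blocks and identify each block with $S^d$.
Fix an expander whose vertices are the clauses of $\psi$.
For a walk $s$ with $\tau$ vertices, a variable is \emph{sampled} if it occurs in a clause on the walk.
In each block, we \emph{mark} the first $b$ sampled variables, or all of them if there are fewer.
At most $3\tau/b\le4m/L$ blocks contain an unmarked sampled variable.

\paragraph{Surfaces.}
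Fix distinct $\omega_1,\ldots,\omega_b\in\F$.
For each $s$ and each block $v$, choose a curve $C_v:\F\to\F^d$ of degree less than $b$ such that $C_v(\omega_j)$ is the $j$th marked variable of the block, whenever that variable exists.
For $U_v,V_v\in\F^d$, define
\[
 \gamma_v(a_0,a_1,a_2)=C_v(a_0)+a_1U_v+a_2V_v.
\]
Let $\Lambda=\F\times\F\times(\F\setminus\{0\})$.
Let $\mathcal P$ be the set of polynomials in $a_0,a_1,a_2$ with individual degrees at most $Db$, $D$, and $D$, respectively.
If $g$ has total degree at most $D$, then $g\circ\gamma_v\in\mathcal P$.

We have $\log|\mathcal P|=O(D^3b^2)=o(\log n)$.
Fix an order on $\mathcal P$.
A sorted list $Q=(Q_1,\ldots,Q_m)$ of its elements is determined by their multiplicities, and can therefore be described with $n^{o(1)}$ bits.

\paragraph{Records.}
A \emph{record} is a triple $\mu=(\lambda,f,y)$, where $\lambda\in\Lambda$, $f\in\F$, and $y$ is a binary string of length at most $b$.
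It is \emph{consistent} with $P\in\mathcal P$ if $P(\lambda)=f$ and $P(\omega_j,0,0)$ equals the $j$th bit of $y$ for every $j\le|y|$.
There are at most $2^{6b}\le2^\ell$ records, so we can give each a distinct graph $G_\mu$ from Lemma~\ref{lem:code}.

\begin{algorithm}[ht]
\caption{The verifier with proof tables $\Pi_1,\Pi_2,\Pi_3,\Pi_4$}\label{alg:verifier}
\small
\begin{algorithmic}[1]
\State Choose uniformly a walk $s$, vectors $U,V\in(\F^d)^m$, $\lambda\in\Lambda^m$, $r\in\{\pm1\}^t$, and a tag array $Y$.
\State Set $z=(s,U,V)$ and $\xi=(\gamma_v(\lambda_v))_{v\in[m]}$.
\State Read $F=\Pi_1(\xi)\in\F^m$.
\State Read $(y,Q,Y')=\Pi_2(z,Y)$. Here $y$ is an assignment to the sampled variables that satisfies all clauses on $s$, $Q\in\mathcal P^m$ is sorted, and $Y'$ is a tag array.
\State Set $\mu_v=(\lambda_v,F_v,y_v)$, where $y_v$ lists the values of $y$ on the marked variables of block $v$.
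\State Set $x=\word(G(\boldsymbol\mu),r)$ and read $x'=\Pi_3(z,x)\in\{\pm1\}^T$.
\State Set $p=Y'[x']$ and read $p'=\Pi_4(z,x,p)$.
\State Accept if all answers have the stated form, $p'=Y[x]$, and $x'=\word(G(\boldsymbol\mu'),r')$ for some $r'$ and some $\boldsymbol\mu'$ in which every $\mu'_v$ is consistent with $Q_v$.
\end{algorithmic}
\end{algorithm}

The coins, queries, and answers all have $O(t)$ bits, and the verifier runs in $2^{O(t)}$ time.

\subsection{Completeness}

\begin{lemma}\label{lem:complete}
If $\psi$ is satisfiable, then some proof is always accepted.
In this proof, $y$ and $Q$ depend only on $z$.
Moreover, for each $z$, there is a permutation $\pi_z$ of the $T$ positions such that $Y'=\pi_zY$, $x'=\pi_zx$, and $p'=\pi_z^{-1}p$.
\end{lemma}
\begin{proof}
Fix a satisfying assignment, and interpolate its values on block $v$ by a polynomial $g_v$ of total degree at most $D$.
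Let $\Pi_1(\xi)=(g_v(\xi_v))_v$, and let $y$ be the restriction of the assignment to the sampled variables.
Obtain $Q$ by sorting the polynomials $g_v\circ\gamma_v$, and let $\pi_z$ permute the blocks of positions in the same way.
The record $\mu_v$ is consistent with $g_v\circ\gamma_v$, so $\pi_zx$ has the required form.
Finally, $\pi_z^{-1}\bigl((\pi_zY)[\pi_zx]\bigr)=Y[x]$.
\end{proof}

\subsection{Soundness}

Suppose that some proof is accepted with probability at least $2^{-\sigma}$.
We condition on acceptance and on $Y$ having the property of Lemma~\ref{lem:tags} for $\Pi_4(z,\cdot,\cdot)$.
This event has probability at least $2^{-\sigma}-2^{-T}\ge2^{-2\sigma}$.
\emph{All probabilities and entropies concerning the verifier in this subsection refer to this conditioned distribution.}
In particular,
\begin{equation}\label{eq:coins}
 \df(s,U,V,\lambda,r,Y)\le2\sigma.
\end{equation}
Given $(s,U,\lambda)$, the map from $V$ to $\xi$ is a bijection.
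Hence, we also have
\begin{equation}\label{eq:fresh}
 \df(s,U,\lambda\mid\xi)\le2\sigma.
\end{equation}

We write $o_L(X)$ for a quantity bounded by $f(L)X$ for all sufficiently large $n$, where $f(L)\to0$ as $L\to\infty$.
The function $f$ may depend on $A$, but not on the formula or the proof.

We first recover one polynomial for each block, independently of $\lambda$.

\begin{lemma}\label{lem:extract}
There are polynomials $P_1,\ldots,P_m\in\mathcal P$, determined by $(z,Y)$, such that the expected number of blocks $v$ with $\mu_v$ inconsistent with $P_v$ is $o_L(m)$.
\end{lemma}
\begin{proof}
For each accepted outcome, fix a choice of $(\boldsymbol\mu',r')$ in the last line of Algorithm~\ref{alg:verifier}.
By \eqref{eq:coins} and Markov's inequality, with probability $1-o_L(1)$ over $(z,Y)$, the conditional law of $r$ has deficiency at most $t/L$.
Condition on such a value of $(z,Y)$, which also fixes $Q$ and $Y'$.

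The pair $(G(\boldsymbol\mu),G(\boldsymbol\mu'))$ has entropy at most $12mb=6t/L$.
By Lemma~\ref{lem:tags}, any two outcomes satisfy \eqref{eq:dist} with $\delta=18/L$.
Lemmas~\ref{lem:iso} and~\ref{lem:blocks} thus give a fixed map $\pi$ such that $\mu_v=\mu'_{\pi(v)}$ for all but $o_L(m)$ blocks in expectation.
We set $P_v=Q_{\pi(v)}$.
For the other values of $(z,Y)$, we choose $P_v$ arbitrarily.
\end{proof}

These polynomials may depend on the walk $s$.
We next show that most of them are restrictions of polynomials determined by $\xi$ alone.
The following consequence of Lemma~\ref{lem:ldt} handles a single block with uniform coins.

\begin{lemma}[*]\label{lem:decode}
Let $\nu(\cdot\mid\zeta)$ be a distribution on $\F$ for each $\zeta\in\F^d$.
There is a map $\Dec_\nu$ from $\F^d\times\F$ to polynomials of total degree at most $D$ with the following property.
Fix any curve $C$ of degree less than $b$, choose $U,V\in\F^d$ uniformly, and let $\gamma(a_0,a_1,a_2)=C(a_0)+a_1U+a_2V$.
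Choose $P\in\mathcal P$ by any randomized rule depending on $U,V$.
Then choose an independent uniform $\lambda\in\Lambda$, and draw $f$ from $\nu(\cdot\mid\gamma(\lambda))$.
We have
\[
 \Pr\bigl[P(\lambda)=f\text{ and }P\ne\Dec_\nu(\gamma(\lambda),f)\circ\gamma\bigr]\le2^{-\theta b/9}.
\]
\end{lemma}

To apply this lemma to block $v$, we condition on $B_v=(\xi_j,F_j)_{j<v}$, which is a function of $\xi$.

\begin{lemma}\label{lem:entropy}
Each of the following quantities sums to $o_L(mb)$ over $v\in[m]$:
\begin{align*}
 \alpha_v&=\df(\lambda_v\mid B_v,s,U_v,V_v,P_v),&
 \beta_v&=\df(\lambda_v,U_v\mid B_v,s,\xi_v),\\
 \kappa_v&=\df(\xi_v\mid B_v,s),&
 \chi_v&=H(F_v\mid B_v,\xi_v).
\end{align*}
\end{lemma}
\begin{proof}
Let $R=(F_v-P_v(\lambda_v))_{v\in[m]}$.
Describing its support and its nonzero entries gives $H(R)\le m+o_L(m)b=o_L(mb)$, by Lemma~\ref{lem:extract} and $b\to\infty$.
By \eqref{eq:coins}, $\df(\lambda\mid z,Y,R)=o_L(mb)$.
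Every variable in the condition of $\alpha_v$ is determined by $(z,Y,R,\lambda_1,\ldots,\lambda_{v-1})$.
The chain rule therefore proves the first bound.
For the second, \eqref{eq:fresh} gives $\sum_v\beta_v\le\sum_v\df(\lambda_v,U_v\mid s,\xi)\le2\sigma$.

To bound $\kappa_v$, draw a conditionally independent copy $\tilde\lambda$ of $\lambda_v$ given $(B_v,s,U_v,V_v)$, and let $\tilde\xi=\gamma_v(\tilde\lambda)$.
Given $(B_v,s)$, the points $\tilde\xi$ and $\xi_v$ have the same law.
Since $(s,\xi_v,\lambda_v,U_v)$ and $(s,V_v,\lambda_v,U_v)$ determine each other, the chain rule gives
\[
 \df(\lambda_v,U_v,\tilde\lambda\mid B_v,s,\xi_v)\le\beta_v+\alpha_v.
\]
Write $\lambda_v=(a_0,a_1,a_2)$ and $\tilde\lambda=(\tilde a_0,\tilde a_1,\tilde a_2)$.
Eliminating $V_v$, we obtain
\[
 \tilde\xi=C_v(\tilde a_0)+\frac{\tilde a_2}{a_2}\bigl(\xi_v-C_v(a_0)\bigr)
 +\Bigl(\tilde a_1-\frac{\tilde a_2a_1}{a_2}\Bigr)U_v.
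\]
The coefficient of $U_v$ vanishes on a $2^{-b}$ fraction of $\Lambda^2$.
By \eqref{eq:avoid}, it vanishes with probability at most $(\alpha_v+\beta_v+1)/b$.
Otherwise, $\tilde\xi$ determines $U_v$ given $(s,\xi_v,\lambda_v,\tilde\lambda)$.
Thus,
\[
 H(\tilde\xi\mid B_v,s)\ge H(U_v\mid B_v,s,\xi_v,\lambda_v,\tilde\lambda)-d(\alpha_v+\beta_v+1).
\]
It follows that $\kappa_v\le(d+1)(\alpha_v+\beta_v+1)$, which proves the third bound.

Finally, $F$ is a function of $\xi$, so
\[
 \sum_v\chi_v=H(\xi,F)-\sum_vH(\xi_v\mid B_v)\le mdb-\sum_v(db-\kappa_v)=\sum_v\kappa_v.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:assignment}
There is an assignment $\hat y$ to all variables of $\psi$, determined by $\xi$, such that the expected number of blocks containing a sampled variable on which $\hat y$ and $y$ differ is $o_L(m)$.
\end{lemma}
\begin{proof}
For each value of $B_v$, let $\nu_v(\cdot\mid\zeta)$ be the law of $F_v$ given this value and $\xi_v=\zeta$.
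We choose it arbitrarily if the condition has probability zero.
Set $\hat g_v=\Dec_{\nu_v}(\xi_v,F_v)$.
On block $v$, let $\hat y$ be the restriction of $\hat g_v$ to $S^d$, with non-Boolean values replaced by zero.
This assignment is a function of $\xi$.

Given $(B_v,s)$, we compare the actual law of $(U_v,V_v,P_v,\lambda_v,F_v)$ with the experiment of Lemma~\ref{lem:decode}.
In that experiment, we use $C=C_v$ and $\nu=\nu_v$, and draw $P$ from the actual law of $P_v$ given $(B_v,s,U_v,V_v)$.
By the chain rule, the expected KL divergence of the actual law from this experiment is at most
\[
 \df(U_v,V_v\mid B_v,s)+\alpha_v+\chi_v\le\kappa_v+\beta_v+\alpha_v+\chi_v.
\]
Here we used $\df(U_v,V_v,\lambda_v\mid B_v,s)=\kappa_v+\beta_v$.
By \eqref{eq:avoid} and Lemmas~\ref{lem:decode} and~\ref{lem:entropy}, the expected number of blocks with $P_v(\lambda_v)=F_v$ and $P_v\ne\hat g_v\circ\gamma_v$ is $o_L(m)$.

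By Lemma~\ref{lem:extract}, all but $o_L(m)$ blocks in expectation therefore have $\mu_v$ consistent with $\hat g_v\circ\gamma_v$.
In each such block, $\hat y$ and $y$ agree on the marked variables.
At most $4m/L$ blocks contain any other sampled variable.
\end{proof}

\begin{theorem}\label{thm:pcp}
For every positive integer $A$, there is an $\eta_0>0$ such that 3SAT with a sufficiently large number $n$ of clauses has a verifier with the following properties, for some $t$ with $n/\log^{O(1)}n\le t\le O(n/\log^A n)$.
It makes four adaptive queries, its coins, queries, and answers have $O(t)$ bits, and it runs in $2^{O(t)}$ time.
It has perfect completeness and soundness error at most $2^{-\eta_0t}$.
\end{theorem}
\begin{proof}
We take $\eta_0=1/(2L^3)$, so that $\eta_0t=\sigma$.
By Lemma~\ref{lem:complete}, only soundness remains.
Suppose that the input is unsatisfiable and that some proof is accepted with probability at least $2^{-\sigma}$.

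Fix $\xi$, and hence the assignment $\hat y$ of Lemma~\ref{lem:assignment}.
Call a walk \emph{misleading} if there is a set $I$ of at most $\eps_0m/(8\Delta)$ blocks such that $\hat y$ satisfies every clause on the walk with no variable in these blocks.
Since $y$ satisfies all clauses on $s$, Lemma~\ref{lem:assignment} and Markov's inequality show that $s$ is misleading with probability $1-o_L(1)$, averaged over $\xi$.

On the other hand, $mh^d\le4n_1$, so the variables in any such set $I$ occur in at most $\eps_0n_1/2$ clauses.
At least $\eps_0n_1/2$ other clauses are violated by $\hat y$, and the walk must avoid all of them.
For a constant $c_1>0$ independent of $L$, the fraction of misleading walks is therefore at most $2^{m}2^{-c_1\tau}\le2^{-c_1\tau/2}$.
By \eqref{eq:avoid} and \eqref{eq:fresh}, the probability that $s$ is misleading is at most $2(2\sigma+1)/(c_1\tau)=O(1/L)$.
This is a contradiction for sufficiently large $L$.
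\end{proof}

\section{Inapproximability of Max 3-CSP}\label{sec:csp}

We now fix $L$ and replace the last three queries by two variables.
Each of $Y$, $x$, and $p$ will be represented by an array known to one variable and a pointer known to the other.
The two variables can permute such a string by permuting their own parts.
We show that, up to a small loss, they can do no more than simulate the three proof tables.

\subsection{The Instance Construction}

For an array $Z\in\Gamma^{T\times K}$ and a pointer $w\in[K]^T$, let $Z[w]=(Z_{i,w_i})_{i\in[T]}$.
A short message about $Z$ reveals little about $Z[w]$, in the following strong sense.

\begin{lemma}[*]\label{lem:pointer}
For every finite set $\Gamma$ with $|\Gamma|\ge2$ and all $\eta,C>0$, there are $\delta>0$ and $K_0$ such that the following holds for all $K\ge K_0$ and $T\ge1$.
Let $Z$ be uniform in $\Gamma^{T\times K}$, let $M$ be a randomized function of $Z$ with at most $2^{\delta KT}$ values, and let $w\in[K]^T$ be uniform and independent of $(Z,M)$.
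Let $\varrho$ be $|\Gamma|^T$ times the conditional probability, given $(M,w)$, of the observed value of $Z[w]$.
Then $\Pr[\varrho>2^{\eta T+1}]\le2^{-CT}$.
\end{lemma}

Let $K$ be a sufficiently large constant.
Set $\Gamma_1=\{0,1\}^{2L}$, $\Gamma_2=\{\pm1\}$, and $\Gamma_3=\{0,1\}^L$, which are the alphabets of $Y$, $x$, and $p$.
Set $K_1=K_2=K$ and $K_3=K^2$.
Below, $Z_j,Z_j'$ range over $\Gamma_j^{T\times K_j}$, and $w_j,w_j'$ range over $[K_j]^T$.

\paragraph{Variables.}
The instance has three kinds of variables, with the following names and values:
\begin{align*}
 \xi&\longmapsto F,\\
 (z,Z_1,w_2,w_3)&\longmapsto(y,Q,Z_1',w_2',w_3'),\\
 (z,w_1,Z_2,Z_3)&\longmapsto(w_1',Z_2',Z_3').
\end{align*}
We encode the values in a common alphabet of size $2^{O(t)}$, interpreting unused symbols as default values.

\paragraph{Constraints.}
There is one constraint for every tuple $(z,\lambda,r,Z_1,Z_2,Z_3,w_1,w_2,w_3)$.
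This tuple specifies one variable of each kind, where $\xi$ is computed from $(z,\lambda)$.
The constraint runs the verifier with coins $(z,\lambda,r)$ and $Y=Z_1[w_1]$, using the answers
\[
 F,\qquad(y,Q,Y'=Z_1'[w_1']),\qquad x'=Z_2'[w_2'],\qquad p'=Z_3'[w_3'].
\]
It is satisfied if the verifier accepts and the strings $x,p$ computed by the verifier satisfy
\begin{equation}\label{eq:guess}
 Z_2[w_2]=x,\qquad Z_3[w_3]=p.
\end{equation}
The instance has size $N=2^{O(t)}$ and can be constructed in $2^{O(t)}$ time.

\subsection{Completeness and Soundness}

Let $c_*=(|\Gamma_2||\Gamma_3|)^{-T}=2^{-(L+1)T}$.

\begin{lemma}\label{lem:flatten}
If the input formula is satisfiable, the instance has value at least $c_*$.
Otherwise, it has value at most $11\cdot2^{-\sigma/2}c_*$.
\end{lemma}
\begin{proof}
We consider the two cases separately.

\paragraph{YES.}
Take $F,y,Q$, and $\pi_z$ from Lemma~\ref{lem:complete}.
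For $j=1,2$, obtain $Z_j'$ and $w_j'$ by applying $\pi_z$ to the rows of $Z_j$ and the entries of $w_j$.
For $j=3$, use $\pi_z^{-1}$.
Whenever $Z_2[w_2]$ and $Z_3[w_3]$ equal the strings $x,p$ of the honest run with the given coins, the constraint reproduces that run and is satisfied.
These two strings are uniform and independent of each other and of the coins, so this occurs with probability $c_*$.

\paragraph{NO.}
Fix an assignment to the instance, and let $\mathbb P$ be the uniform distribution on its constraints.
Consider the random variable
\[
 W=(z,w_1,w_2,w_3,y,Q,w_1',w_2',w_3').
\]
Once $(z,w_1,w_2,w_3)$ is fixed, $(y,Q,w_2',w_3')$ depends only on $Z_1$, whereas $w_1'$ depends only on $(Z_2,Z_3)$.
Hence, $Z_1$ and $(Z_2,Z_3)$ are independent given $W$, and the probability of a constraint factors as
\begin{equation}\label{eq:factor}
 \mathbb P(\lambda,r)\,\mathbb P(W)\,\mathbb P(Z_1\mid W)\,
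 \mathbb P(Z_2,Z_2'\mid W)\,\mathbb P(Z_3\mid W,Z_2,Z_2').
\end{equation}

We define a random proof for the verifier.
The table $\Pi_1$ is given by the variables of the first kind.
For each $z$, we draw $W$ from its conditional law given $z$, and then fill the other tables as follows.
\begin{enumerate}
\item For each $Y$, draw $Z_1$ given $W$ and $Z_1[w_1]=Y$. Set $\Pi_2(z,Y)=(y,Q,Z_1'[w_1'])$.
\item For each $x$, draw $(Z_2,Z_2')$ given $W$ and $Z_2[w_2]=x$. Set $\Pi_3(z,x)=Z_2'[w_2']$.
\item For each $(x,p)$, draw $Z_3$ given $W$, the pair $(Z_2,Z_2')$ drawn for $x$, and $Z_3[w_3]=p$. Set $\Pi_4(z,x,p)=Z_3'[w_3']$.
\end{enumerate}
The arrays $Z_1'$ and $Z_3'$ are read from the fixed assignment.
If a condition has probability zero, the affected entries are arbitrary.
The proof is independent of the verifier's coins, so it is accepted with probability at most $2^{-\sigma}$.

For a constraint, define the following quantities at its observed values:
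\begin{gather*}
 \varrho_1=|\Gamma_1|^T\,\mathbb P(Z_1[w_1]\mid W),\qquad
 \varrho_2=|\Gamma_2|^T\,\mathbb P(Z_2[w_2]\mid W),\\
 \varrho_3=|\Gamma_3|^T\,\mathbb P(Z_3[w_3]\mid W,Z_2,Z_2').
\end{gather*}
By \eqref{eq:guess}, each satisfied constraint specifies an accepting run on the random proof, together with the samples used for the queried entries.
Distinct constraints specify disjoint events.
The verifier chooses $Y$ with probability $|\Gamma_1|^{-T}$, so the probability of this event is \eqref{eq:factor} divided by $c_*\varrho_1\varrho_2\varrho_3$.
Set $\eta=\sigma/(6T)$, which is a positive constant.
The satisfied constraints with $\varrho_j\le2^{\eta T+1}$ for all $j$ then have total probability at most
\[
 c_*\cdot8\cdot2^{3\eta T}\cdot2^{-\sigma}=8\cdot2^{-\sigma/2}c_*.
\]

To bound the remaining constraints, we apply Lemma~\ref{lem:pointer} with $C=L+2$ to each $(Z_j,w_j)$, using the following conditions and messages.
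\[
\begin{array}{c|c|c|c}
 j&\text{fixed variables}&M&\text{number of values of }M\\ \hline
 1&z,w_2,w_3&(y,Q,w_2',w_3')&\le(2K^3)^T\\
 2&z,w_1&w_1'&\le K^T\\
 3&z,w_1,Z_2&(w_1',Z_2')&\le(K2^K)^T
\end{array}
\]
In the second row, $Z_3$ supplies the randomness of $M$.
In each row, the rest of the condition defining $\varrho_j$ is independent of $Z_j$ given the fixed variables and $M$.
Thus, $\varrho_j$ is exactly the quantity in Lemma~\ref{lem:pointer}.
For sufficiently large $K$, the number of messages is at most $2^{\delta K_jT}$ in all three cases.
The remaining constraints therefore have total probability at most $3\cdot2^{-(L+2)T}\le3\cdot2^{-\sigma/2}c_*$.
\end{proof}

\subsection{Completing the Reduction}

\begin{theorem}\label{thm:main}
For every constant $A$, there is an $\eps>0$ such that a deterministic polynomial-time $N^\eps$-approximation for Max 3-CSP yields a deterministic $2^{O(n/\log^A n)}$-time algorithm for 3SAT with $n$ clauses.
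Consequently, under Hypothesis~\ref{hyp}, Max 3-CSP has no such approximation for some fixed $\eps>0$, even on tripartite instances.
\end{theorem}
\begin{proof}
We may assume that $A$ is a positive integer.
Since $\log N=O(t)$ and $\sigma=t/(2L^3)$, some $\eps>0$ depending only on $A$ satisfies $N^\eps<2^{\sigma/2}/11$ for all sufficiently large $n$.
We construct the instance and run the approximation algorithm.
By Lemma~\ref{lem:flatten}, the returned assignment satisfies more than an $11\cdot2^{-\sigma/2}c_*$ fraction of the constraints if and only if the input formula is satisfiable.
The total time is $2^{O(t)}=2^{O(n/\log^A n)}$.
\end{proof}

The reduction is deterministic, so a bounded-error randomized approximation would likewise give a bounded-error randomized algorithm for 3SAT with the same time bound.

\section{Omitted Proofs}\label{sec:omitted}

\subsection{Proof of Lemma~\ref{lem:code}}
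\begin{proof}
There are at least $\ell^{3\ell/2}2^{-O(\ell)}$ labeled simple cubic graphs on $\ell$ vertices~\citep{BC78}, and almost all have edge expansion at least $1/10$~\citep{Bol88}.
We choose such expanders greedily.
After choosing $G$, we discard every graph that contains all but at most $\ell/10$ edges of some relabeling of $G$.
This relation is symmetric, since all the graphs have equally many edges.

A discarded graph is specified by a relabeling, a subset of retained edges, and at most $\ell/10$ new edges.
Each step therefore discards at most $\ell!\,2^{3\ell/2}\ell^{\ell/5}\le\ell^{6\ell/5}2^{O(\ell)}$ graphs.
We can continue for at least $\ell^{3\ell/10}2^{-O(\ell)}\ge2^\ell$ steps.
Exhaustive search takes $2^{O(\ell\log\ell)}$ time.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:decode}}
\begin{proof}
Set $\beta=q^{-\theta/8}$.
Since $D=O(q^{1/4})$, we have $\beta>(D/q)^\theta$.
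Consider a uniform $\zeta\in\F^d$ and a value $f$ drawn from $\nu(\cdot\mid\zeta)$.
Let $\mathcal L$ consist of the polynomials $g$ of total degree at most $D$ with $\Pr[f=g(\zeta)]\ge\beta$.
Two distinct polynomials agree on at most a $D/q$ fraction of points.
If $\mathcal L$ had $k=\lceil2/\beta\rceil$ members, inclusion--exclusion would give $1\ge k\beta-k^2D/q>1$.
Thus, $|\mathcal L|\le2/\beta$.
Let $\Dec_\nu(\zeta,f)$ be the first $g\in\mathcal L$ with $g(\zeta)=f$.
If there is none, we call $(\zeta,f)$ \emph{unexplained} and return the zero polynomial.

We first bound the probability that $P(\lambda)=f$ and $(\gamma(\lambda),f)$ is unexplained.
Define a random table $f^*$ independently at each $\zeta$.
Draw $f$ from $\nu(\cdot\mid\zeta)$, keep it if $(\zeta,f)$ is unexplained, and otherwise replace it by a uniform field element.
Every polynomial of total degree at most $D$ has expected agreement at most $\beta+1/q\le2\beta$ with $f^*$.
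By Hoeffding's inequality and a union bound, the probability that some such polynomial has agreement at least $3\beta$ is at most $q^{(D+1)^d}\exp(-2\beta^2q^d)\le\beta$.

Write $\lambda=(a_0,a_1,a_2)$, and fix $a_0$ and $a_2\ne0$.
Conditional on $U\ne0$, the map $a_1\mapsto\gamma(a_0,a_1,a_2)$ parametrizes a uniform line.
The restriction of $P$ is a polynomial of degree at most $D$ on this line, chosen independently of $a_1$.
Such a randomized choice does no better than the best fixed polynomial for each line.
By Lemma~\ref{lem:ldt},
\[
 \Pr[P(\lambda)=f^*(\gamma(\lambda))]\le\beta+q^{-d}+6\beta\le8\beta.
\]
This also bounds the probability of the event under consideration.

In the remaining case of the event in the lemma, some $g\in\mathcal L$ has $g\circ\gamma\ne P$ and $g(\gamma(\lambda))=P(\lambda)$.
Both polynomials have total degree at most $D(b+2)$.
By the Schwartz--Zippel lemma and a union bound, this has probability at most $2D(b+2)/(\beta(q-1))\le\beta$.
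The total is at most $9\beta\le q^{-\theta/9}$ for sufficiently large $q$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:pointer}}
\begin{proof}
We construct an event $\mathcal G$ with $\Pr[\neg\mathcal G]\le2^{-CT-1}$ such that, for every message $k$, pointer $w$, and string $a\in\Gamma^T$,
\begin{equation}\label{eq:dominate}
 \Pr[\mathcal G,\ M=k,\ Z[w]=a\mid w]\le2^{\eta T}|\Gamma|^{-T}\Pr[M=k].
\end{equation}
This suffices, because each value of $(M,w,Z[w])$ with $\varrho>2^{\eta T+1}$ then has at least half of its probability outside $\mathcal G$.
Both properties of $\mathcal G$ are preserved by averaging over the internal randomness of $M$, so we may assume that $M$ is a function of $Z$.

Put $\rho=2^{\eta/2}/|\Gamma|$.
We partition each set $M^{-1}(k)$ as in \citet{GLMWZ16} and \citet{CDGS18}.
Suppose that its remaining subset $R$ has density at least $2^{-2\delta KT}$ among all arrays.
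Choose a maximal set $I$ of cells, possibly empty, for which some assignment to $I$ occurs in at least a $\rho^{|I|}$ fraction of $R$.
Remove the arrays of $R$ with this assignment as one part.
Their fraction in $R$ is at most $|\Gamma|^{-|I|}2^{2\delta KT}$, so $|I|\le4\delta KT/\eta$.
By maximality, every assignment to $j$ cells outside $I$ occurs in at most a $\rho^j$ fraction of this part.
We repeat until the density of $R$ falls below the threshold.
Over all messages, the arrays left over have density at most $2^{-\delta KT}$.

Let $\zeta=\eta/(2\log|\Gamma|)$.
Define $\mathcal G$ to be the event that $Z$ belongs to a part and that $w$ selects at most $\zeta T$ cells of the set $I$ of this part.
For such a part and pointer, each value of $Z[w]$ has conditional probability at most $2^{\eta T/2}|\Gamma|^{-T+\zeta T}=2^{\eta T}|\Gamma|^{-T}$.
Summing over the parts proves \eqref{eq:dominate}.

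For a fixed part, the number of selected cells of $I$ is a sum of independent indicators with mean $|I|/K\le4\delta T/\eta$.
The Chernoff bound therefore gives
\[
 \Pr[\neg\mathcal G]\le2^{-\delta KT}+\Bigl(\frac{4e\delta}{\eta\zeta}\Bigr)^{\zeta T}.
\]
We first choose $\delta$ and then $K_0$ so that both terms are at most $2^{-(C+2)T}$.
\end{proof}

\end{document}
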